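# Linearization of rational maps in positive characteristic: the conjectures of Herman and Lindahl

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a rational map of degree $d\ge2$ over a non-Archimedean field of characteristic $p$, with an indifferent fixed point at which small divisors occur. We prove that if $f$ is analytically linearizable there, then $f$ is post-critically finite. Hence $f$ is never linearizable when $d<p$, and typical polynomials are not linearizable, as Herman conjectured. For polynomials we give a necessary and sufficient condition for linearizability. The condition conjectured by Lindahl turns out to be false in every characteristic. The main tool is the invariant vector field underlying Chapoton's series $\Omega_q$.

## 1. Introduction

Let $K$ be a complete non-Archimedean field of characteristic $p>0$, with valuation ring $\mathcal O$. We may assume that $K$ is algebraically closed. Let $f(z)=\lambda z+\cdots$ be a convergent series, where $\lambda\neq0$ is not a root of unity. There is a unique formal series $\varphi=z+\cdots$ with $\varphi\circ f=\lambda\varphi$. We call $f$ *linearizable* if $\varphi$ converges near $0$.

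We say that $\lambda$ *has small divisors* if
$$0<|\lambda^\ell-1|<1\quad\text{for some }\ell\ge1 .$$
Otherwise $f$ is always linearizable [HY]. In a locally compact field of characteristic $p$, every $\lambda$ with $|\lambda|=1$ that is not a root of unity has small divisors. Such multipliers violate the Siegel and Brjuno conditions, and Herman and Yoccoz [HY] asked what happens for them.

Herman [He, p. 147] conjectured that $f$ is typically not linearizable, even when it is a polynomial. Lindahl [L1, Conjecture 2.2] proposed a precise form (see also [Re]):

> If $0<|\lambda-1|<1$, a polynomial $\lambda z+\sum_{i\ge2}a_iz^i$ is linearizable if and only if $a_i=0$ whenever $p\nmid i$.

### Previous results

Lindahl proved the "if" part. For odd $p$ he proved that $\lambda z+az^2$ and $\lambda z+az^{p+1}$ are not linearizable when $a\ne0$ [L1, L2].

The strongest results I know of are Ren's [Re]. He gave a sufficient condition for a germ with $|\lambda-1|<1$ to be non-linearizable. With it he confirmed the conjecture for three families:

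- the binomials $\lambda z+az^n$;
- the trinomials $\lambda z+az^2+bz^p$, for $p\ge5$;
- the cubics $\lambda z+az^2+bz^3$, for $p\ge5$, when $a\ne0$ and $1\le|1-b/a^2|\ne|1-\lambda|^{-1}$.

The general cubic was left open.

### New results

Throughout, $f\in K(z)$ has degree $d\ge2$, $f(0)=0$, and $\lambda=f'(0)$ has small divisors. We fix $\ell$ as above and put
$$g=f^\ell,\qquad q=\lambda^\ell,\qquad t=q-1 .$$
Exponents on $f$ and $g$ denote iterates. Since $|t|<1$, the power $q^b$ is defined for every $b\in\mathbb Z_p$.

**Theorem A.** *If $f$ is linearizable, then every critical point of $f$ has a finite orbit.*

**Corollary B.**

1. *If $d<p$, then $f$ is not linearizable.*
2. *Let $f=\lambda z+h(z)$ with $h\in z^2K[z]$. Suppose that $\lambda$ is transcendental over the field generated by the coefficients of $h$. Then $f$ is linearizable if and only if $h'=0$.*

The bound in (1) is sharp, because $\lambda z+z^p$ is linearizable. By (2), when $(p,d)\ne(2,2)$, the linearizable polynomials of degree $d$ with small divisors lie in a countable union of proper algebraic subsets of the coefficient space. Over a locally compact field they therefore have Haar measure zero. This proves Herman's conjecture for polynomials. (For $p=d=2$ one always has $h'=0$.)

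The next theorem characterizes the linearizable polynomials.

**Theorem C.** *Let $f=\lambda z+\sum_{i\ge2}a_iz^i$ be a polynomial, and let $U=\{|z|<\min_i|a_i|^{-1/(i-1)}\}$ be the Fatou component of $0$. The following are equivalent.*

1. *$f$ is linearizable.*
2. *For every $n$, every cycle of $g$ of length $n$ in $U$ has multiplier $q^{nb}$ for some $b\in\mathbb Z_p^\times$, which may depend on the cycle.*

*The implication (1)⇒(2) holds for every rational map, with $U$ the Fatou component of $0$.*

**Theorem D.** *Suppose that $f^*\omega=\kappa\omega$ for a nonzero rational tensor $\omega=R(z)\,dz^m$ and a constant $\kappa\ne1$. Then $f$ is linearizable. In particular, if $Q\ge3$ is a power of $p$ and $\alpha^{Q-1}=\lambda$, then*
$$z(\alpha+z)^{Q-1}$$
*is linearizable. All of $z,z^2,\dots,z^Q$ occur in this polynomial, so Lindahl's conjecture is false for every $p$.*

### Method

Chapoton [Ch] defines a tree series $\Omega_q$ by a linear $q$-difference equation. Its recursion suggests denominators $\prod_j(q^j-1)$, but he shows that it has only *simple* poles at roots of unity. If the one-vertex tree is sent to $z^2\partial_z$, his equation says that the vector field $z+\Omega_q/(q-1)$ is invariant under $q(z+z^2)$. This vector field is $X=\varphi/\varphi'$.

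In characteristic $p$, a single factor $q^n-1$ is at worst exponentially small in $n$, whereas $\prod_{j\le n}(q^j-1)$ is super-exponentially small. So $X$ always converges near $0$ (§2). If $\varphi$ converges too, the gap between these two rates lets us continue $X$ to the whole Fatou component. This constrains the multipliers there (§3) and produces many periodic points (§4). A height argument then gives Theorem A (§5). The converse in Theorem C is proved in §6.

The field $X$ is an analogue of the $p$-adic iterative logarithm [Lu, RL], and we construct it by a $q$-Mahler expansion (compare [Co]). The height argument is inspired by [BIR] and [Hu].

## 2. The invariant vector field

Let $\nu$ be the $p$-adic valuation. Then $|q^n-1|=|t|^{p^{\nu(n)}}$. The mean of $p^{\nu(j)}$ over $1\le j\le n$ is
$$1+\sum_{i\ge1}(p^i-p^{i-1})\frac{\lfloor n/p^i\rfloor}{n},$$
which tends to infinity. Hence, with $D_n=\prod_{j=1}^n|q^j-1|$,
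$$|q^n-1|\ge|t|^n,\qquad D_n^{1/n}\to0. \tag{2.1}$$

Put $P_n(x)=\prod_{i=0}^{n-1}(x-q^i)$. The Gaussian binomial coefficients ${m\brack n}$ lie in $\mathbb F_p[q]\subset\mathcal O$ and satisfy the classical identities
$$x^N=\sum_{n=0}^N{N\brack n}P_n(x),\qquad P_n(q^m)=q^{\binom n2}{m\brack n}\prod_{j=1}^n(q^j-1). \tag{2.2}$$

Let $T$ be the operator $R\mapsto R\circ g$. Write formally $z=\sum_{m\ge1}w_m\varphi^m$, and define
$$G_n=P_n(T)z=\sum_{m\ge n}w_mP_n(q^m)\varphi^m . \tag{2.3}$$
Each $G_n$ is an $\mathcal O$-linear combination of iterates of $g$. Finally, put
$$\delta_k=g^{p^k}(z)-z,\qquad X_k=\frac{\delta_k}{q^{p^k}-1}=\frac{\delta_k}{t^{p^k}},\qquad X=\frac{\varphi}{\varphi'} .$$

**Lemma 2.1.** *We have $X_k\to X$ coefficientwise, and*
$$X_k=\sum_{n\ge1}{p^k-1\brack n-1}\frac{G_n}{q^n-1},\qquad X=\sum_{n\ge1}(-1)^{n-1}q^{-\binom n2}\frac{G_n}{q^n-1}. \tag{2.4}$$
*If $g\in\mathcal O[[z]]$, then $X$ converges for $|z|<|t|$, and no $\delta_k$ has a zero with $0<|z|<|t|^2$.*

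*Proof.* Let $N=p^k$, so that $q^N\to1$. Then
$$X_k=\sum_m w_m\frac{q^{Nm}-1}{q^N-1}\varphi^m\longrightarrow\sum_m mw_m\varphi^m=\frac{\varphi}{\varphi'} .$$
The first formula in (2.4) follows from (2.2) and the identity ${N\brack n}=\frac{q^N-1}{q^n-1}{N-1\brack n-1}$. The second follows because $z^n$ divides $G_n$ and
$${N-1\brack n-1}\longrightarrow\prod_{j=1}^{n-1}\frac{q^{-j}-1}{q^j-1}=(-1)^{n-1}q^{-\binom n2}.$$

If $g\in\mathcal O[[z]]$, then $G_n\in z^n\mathcal O[[z]]$. By (2.1), the $n$-th terms in (2.4) have absolute value at most $|z/t|^n$, which gives the convergence. For $0<|z|<|t|^2$, the first term $G_1/t$ has absolute value $|z|$ and all other terms are smaller. ∎

The second formula in (2.4) is the form of Chapoton's simple-pole property that we use.

**Proof of Theorem D.** After rescaling $z$ we have $g\in\mathcal O[[z]]$, so $X$ converges near $0$. Differentiating $\varphi\circ f=\lambda\varphi$ gives $X\circ f=f'X$. Thus the convergent Laurent series $\Psi=RX^m$ satisfies $\Psi\circ f=\kappa\Psi$.

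Expanding $\Psi$ in powers of $\varphi$ shows that $\Psi$ is a constant multiple of $\varphi^e$, where $\lambda^e=\kappa$. As $\kappa\neq1$, we have $e\ne0$. After a further rescaling, $(\varphi/z)^e\in1+z\mathcal O[[z]]$. Inside $1+zK[[z]]$, integrality is preserved by inverses, by roots of order prime to $p$, and by $p$-th roots. So $\varphi/z$ is integral, and $\varphi$ converges.

For $f=z(\alpha+z)^{Q-1}$ we have $f'=\alpha(\alpha+z)^{Q-2}$. Hence $\omega=z^{2-Q}dz^{Q-1}$ satisfies $f^*\omega=\lambda\omega$. All the monomials occur because $\binom{Q-1}{j}\equiv(-1)^j\pmod p$. ∎

This polynomial is the familiar quotient of the additive map $\alpha w+w^Q$ by $z=w^{Q-1}$.

## 3. Continuation to the Fatou component

We use the following part of Rivera-Letelier's classification of Fatou components ([RL]; for arbitrary $K$, see [Be, Chapter 9]).

> The Berkovich Fatou component containing an indifferent fixed point is mapped bijectively to itself. It is the complement of finitely many disjoint closed discs, whose boundary points are of type II and lie in the Julia set.

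Let $U$ be the set of $K$-points of the component containing $0$, and let $\partial U$ be its Berkovich boundary. After a Möbius change of coordinate fixing $0$,
$$U=\{|z|<1\}\setminus\bigcup_i\{|z-z_i|\le r_i\},$$
where the removed discs are disjoint and lie in $\{|z|<1\}$. For a polynomial, the change of coordinate is a rescaling and no disc is removed.

For small $\varepsilon>0$, the connected affinoids
$$V_\varepsilon=\{|z|\le1-\varepsilon,\ |z-z_i|\ge r_i+\varepsilon\text{ for all }i\}$$
exhaust $U$. We write $\|\cdot\|_V$ for the supremum norm on $V$, and $|\cdot|_\rho$ for the Gauss norm of centre $0$ and radius $\rho$.

**Lemma 3.1.** *For every $n\ge1$, $|g^n(z)-z|_1=1$.*

*Proof.* Put $R=g^n(z)-z$. Since $g^n(U)=U$, we have $|R|_1\le1$. Suppose that $|R|_1<1$. Choose representatives $b_j\in\mathcal O$ of the residue classes that contain poles of $R$. For small $\varepsilon$, the function $R$ has no pole on the open affinoid
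$$\{|z|<1+\varepsilon,\ |z-b_j|>1-\varepsilon\text{ for all }j\},$$
and $|R|<1-\varepsilon$ there by the maximum principle. So $g^n$ preserves this affinoid, and the Gauss point lies in the Fatou set. But the Gauss point belongs to $\partial U$. ∎

**Lemma 3.2 (two-constants estimate).** *Let $\Delta\subset U$ be a small closed disc about $0$, and let $\varepsilon>0$ be small. There is $\theta>0$ such that $\|R\|_{V_\varepsilon}\le\|R\|_\Delta^\theta$ for every $R\in K(z)$ with $|R|\le1$ on $U$.*

*Proof.* Let $\zeta$ be the boundary point of $\Delta$, and let $\Sigma$ be the finite tree spanned by $\zeta$ and $\partial U$. Take as vertices its ends, its branch points, $\zeta$, and the boundary points of $V_\varepsilon$. For $R\neq0$, the function $u=-\log|R|$ is nonnegative on $\Sigma$.

At a point of $\Sigma\setminus\partial U$, the outgoing slopes of $u$ in all directions sum to zero. Directions outside $\Sigma$ contain no pole, so they have nonnegative slope. Hence the outgoing slopes along $\Sigma$ have sum at most zero. In particular $u$ is concave on each edge.

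Let $x\notin\partial U$ be a vertex. Let its neighbours be $y_i$, at distances $l_i$, and let $m_i$ be the corresponding outgoing slopes. Concavity gives $0\le u(y_i)\le u(x)+l_im_i$. Therefore
$$m_j\le-\sum_{i\ne j}m_i\le u(x)\sum_{i\ne j}l_i^{-1}.$$
So $u(y_j)\le Cu(x)$, where $C$ depends only on the tree.

Following the path from a boundary point $x$ of $V_\varepsilon$ to $\zeta$, we get $u(\zeta)\le C'u(x)$. The maximum principle gives the lemma with $\theta=1/C'$. ∎

**Proposition 3.3.** *Suppose that $f$ is linearizable.*

1. *$X$ extends analytically to $U$, and $X_k\to X$ uniformly on each $V_\varepsilon$.*
2. *If $c\in U$ and $g^n(c)=c$, then $(g^n)'(c)=q^{nb}$ for some $b\in\mathbb Z_p^\times$.*

*Proof.* (1) Choose $r<1$ so small that $\Delta=\{|z|\le r\}$ lies in $U$, that $\varphi$ converges on $\Delta$ with $|\varphi|\le r$, and that $|w_m|r^m\le r$ for all $m$. This is where linearizability is used.

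By (2.2) and (2.3), $\|G_n\|_\Delta\le D_n$. Also $|G_n|\le1$ on $U$, because $G_n$ is an $\mathcal O$-linear combination of iterates of $g$. Lemma 3.2 gives
$$\|G_n\|_{V_\varepsilon}\le D_n^\theta . \tag{3.1}$$
So on $V_\varepsilon$ the $n$-th terms in (2.4) are bounded by $D_n^\theta|t|^{-n}$. This bound is independent of $k$ and tends to zero by (2.1). Assertion (1) follows.

(2) Replacing $\ell$ by $n\ell$, we may assume that $n=1$. Let $\mu=g'(c)$. Then $G_j'(c)=P_j(\mu)$ for all $j$. By (3.1) and Cauchy's estimate,
$$\prod_{i<j}|\mu-q^i|\le C D_j^\theta .$$
Taking $j$-th roots shows that $\mu$ is at distance zero from the compact set $q^{\mathbb Z_p}$. So $\mu=q^b$ with $b\in\mathbb Z_p$.

Let $\bar b\in\mathbb F_p$ be the class of $b$. We have $X(c)=\lim X_k(c)=0$ and
$$X'(c)=\lim_k\frac{\mu^{p^k}-1}{t^{p^k}}=\lim_k\Big(\frac{q^b-1}{t}\Big)^{p^k}=\bar b .$$
It remains to show that the zeros of $X$ are simple.

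The derivation $E=X\partial_z$ satisfies $E\varphi^m=m\varphi^m$. Since $m^p=m$ in $K$, we get $E^pz=Ez$ near $0$. By the identity theorem, $E^{p-1}X=X$ on $U$. If $X$ had a multiple zero at $c$, each application of $E$ would raise the order of vanishing at $c$, contradicting this identity. So $\bar b\ne0$. ∎

This proves (1)⇒(2) in Theorem C.

## 4. Counting periodic points

**Proposition 4.1.** *If $f$ is linearizable, there is $C>0$ such that, for all large $k$, the map $g^{p^k}$ has at least $C(p+1)^k$ distinct fixed points in $U$.*

What matters in §5 is that this number is much larger than the period $p^k$.

Fix $s_*>0$ such that the annulus $\{\exp(-2s_*)\le|z|<1\}$ lies in $U$. For a radius $\rho$ in this range, put
$$\xi=|X|_\rho/\rho,\qquad e_k=|\delta_k|_\rho/\rho .$$
The identity theorem gives $\xi>0$. By Proposition 3.3, $e_k=|t|^{p^k}\xi$ once $k$ is large in terms of $\rho$. The next lemma says when this equality begins to hold.

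**Lemma 4.2.** *If $e_k\xi^{p-1}<1$, then $e_k=|t|^{p^k}\xi$.*

*Proof.* Let $\mathcal H$ be the completion of $K(z)$ for $|\cdot|_\rho$. It contains $X$. On $\mathcal H$, the operator $\partial=\partial_z$ has norm $1/\rho$, and $E=X\partial$ has norm $\xi$.

If $e_j<1$, then $\sigma_j=T^{p^j}$ extends to an isometry of $\mathcal H$ satisfying
$$\|\sigma_j-1-\delta_j\partial\|\le e_j^2. \tag{4.1}$$
Indeed, the functions $R\in K(z)^\times$ with $|\sigma_jR/R-1-\delta_jR'/R|_\rho\le e_j^2$ form a multiplicative group, and this group contains the constants and all linear polynomials.

By (4.1), the operators $S_j=(\sigma_j-1)/t^{p^j}$ converge to $E$ in norm. Since $S_{j+1}=S_j^p$, we obtain $E^p=E$, and so $\xi\ge1$. The hypothesis therefore gives $e:=e_k<1$. Moreover $\sigma_k$ commutes with the $S_j$, hence with $E$.

Put $a=\delta_k/X\in\mathcal H$. Then $\delta_k\partial=aE$ and $|a|_\rho\,\xi=e$. We have $E\delta_k=E(\sigma_k-1)z=(\sigma_k-1)X$, so (4.1) gives
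$$|E(a)|_\rho=\Big|\frac{(\sigma_k-1)X-\delta_kX'}{X}\Big|_\rho\le e^2 .$$

Consider a product of $p$ factors $a$ and $p$ factors $E$. Interchanging an adjacent $E$ and $a$ changes it by an operator of norm at most $e^{p-1}\cdot e^2$. Combining this with (4.1), we find that, up to errors of norm at most $e^{p+1}$,
$$\sigma_{k+1}-1=(\sigma_k-1)^p\equiv(aE)^p\equiv a^pE^p=a^pE .$$
Applying this to $z$ gives $|\delta_{k+1}-a^pX|_\rho\le\rho e^{p+1}$. By hypothesis, $|a^pX|_\rho=\rho e^p\xi^{1-p}$ is strictly larger. Hence
$$e_{k+1}/\xi=(e_k/\xi)^p .$$

In particular $e_{k+1}\le e_k$, so the hypothesis also holds for $k+1$. By induction, $(e_k/\xi)^{p^j}=e_{k+j}/\xi$ for all $j$. For large $j$ the right side equals $|t|^{p^{k+j}}$, and the lemma follows. ∎

**Proof of Proposition 4.1.** Write $\rho=\exp(-s)$, and put
$$\tau=-\log|t|,\qquad x(s)=\log\xi,\qquad y_k(s)=-\log e_k .$$
The function $x$ is continuous on $(0,2s_*]$. The function $y_k$ is continuous, piecewise affine and concave on $[0,2s_*]$. By Lemma 3.1, $y_k(0)=0$, so $y_k(s)/s$ is nonincreasing.

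Take $k$ so large that $y_k=p^k\tau-x$ on $[s_*,2s_*]$ and $x(s_*)<p^{k-1}\tau$. Let $(s_k,s_*]$ be the largest interval of this form on which $x<p^{k-1}\tau$. On this interval,
$$y_k=p^k\tau-x\iff y_k>(p-1)x .$$
The forward implication is immediate, and the reverse one is Lemma 4.2. The left condition is closed, the right one is open, and both hold at $s_*$. So both hold on all of $(s_k,s_*]$.

In particular $y_k>(p^k-p^{k-1})\tau$ on this interval. Since $y_k(0)=0$, it follows that $s_k>0$, and then $x(s_k)=p^{k-1}\tau$.

We have $s_{k+1}\le s_k$, and
$$y_{k+1}(s_{k+1})=(p^{k+1}-p^k)\tau,\qquad y_{k+1}(s_k)=(p^{k+1}-p^{k-1})\tau .$$
As $y_{k+1}(s)/s$ is nonincreasing,
$$\frac{s_{k+1}}{s_k}\le\frac{p^2-p}{p^2-1}=\frac p{p+1}.$$
Therefore $y_k'(0^+)\ge y_k(s_k)/s_k\ge C'(p+1)^k$ for some $C'>0$.

By the theory of Newton polygons, $\delta_k$ has $y_k'(0^+)-y_k'(s_*^+)$ zeros in $\{\exp(-s_*)\le|z|<1\}$. The slope $y_k'(s_*^+)=-x'(s_*^+)$ does not depend on $k$. All these zeros are simple, by Proposition 3.3(2). ∎

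## 5. Proof of Theorem A and Corollary B

Assume that $f$ is linearizable. Let $F_0\subset K$ be the field generated by its coefficients.

### 5.1. The multipliers lie in a group of finite rank

If $b_1,\dots,b_r\in\mathbb Z_p$ are linearly independent over $\mathbb Z$, then $q^{b_1},\dots,q^{b_r}$ are algebraically independent over $\mathbb F_p$ (compare [AMP]). Indeed, $\mathbb F_p[[t]]/(t^{p^k})$ is the group algebra of $\mathbb Z/p^k\mathbb Z$, with $q^b$ corresponding to the class of $b$. Taking $k$ large shows that finitely many distinct powers $q^b$ are linearly independent over $\mathbb F_p$.

Since $F_0$ has finite transcendence degree, the group
$$\{b\in\mathbb Z_p:\ q^b\text{ is algebraic over }F_0\}$$
has finite rank. Choose a maximal independent family $b_1,\dots,b_r$ in it, and let $\Gamma$ be the multiplicative group generated by the $q^{b_i}$. Multipliers are algebraic over $F_0$. So, by Proposition 3.3, the multiplier of every cycle of $f$ in $U$ has a positive power in $\Gamma$.

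### 5.2. Heights and Green functions

Let $\Phi$ be a homogeneous lift of $f$ over $F_0$, and let $\wedge$ denote the determinant on $K^2$. By Euler's identity there is a form $W$ of degree $2d-2$ such that
$$\Phi(P)\wedge D\Phi_P(Y)=W(P)\,(P\wedge Y).$$
It is nonzero because $f'(0)\ne0$. Factor it as $W(P)=\prod_{j=1}^{2d-2}P\wedge B_j$. The points $\beta_j=[B_j]$ are the critical points of $f$.

Let $F$ be a finite extension of $F_0$ containing $\Gamma$ and the coordinates of the $B_j$. It is the function field of a normal projective variety of positive dimension over a finite field. The prime divisors of this variety give absolute values $|\cdot|_v$ satisfying the product formula. Extend each of them to $\overline F$, and let $\mathbb C_v$ be the completion. Put
$$H_v(P)=\lim_n d^{-n}\log\|\Phi^n(P)\|_v,\qquad r_v=\frac{\log|\operatorname{Res}\Phi|_v}{d(d-1)},$$
$$\gamma_v([P],[P'])=-\log|P\wedge P'|_v+H_v(P)+H_v(P')-r_v .$$
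For a finite set $Z$, put $I_v(Z)=\sum_{x\ne y\in Z}\gamma_v(x,y)$, summed over ordered pairs.

The canonical height of $\beta_j$ is $\hat h(\beta_j)=\sum_vH_v(B_j)\ge0$. As the constant field is finite, $\mathbb P^1(F)$ has only finitely many points of bounded height. So $\hat h(\beta_j)=0$ implies that $\beta_j$ has a finite orbit.

We use four standard facts.

- **(G1)** [BR, Chapter 10] We have $\gamma_v(x,y)=-\log\|x,y\|_v+\eta_v(x)+\eta_v(y)$, where $\|\cdot,\cdot\|_v$ is the chordal metric and $\eta_v$ is bounded and continuous. If $\Phi$ has $v$-integral coefficients and unit resultant, then $\gamma_v\ge0$.
- **(G2)** [Ba, Theorem 1.1] There is $C_v$ such that $I_v(Z)\ge-C_vN\log N$ for every set $Z\subset\mathbb P^1(\mathbb C_v)$ of $N\ge2$ points.
- **(G3)** [BR, Chapter 10] For $\beta\in\mathbb P^1(\mathbb C_v)$, the function $\gamma_v(\cdot,\beta)$ extends continuously to the Berkovich line, with values in $(-\infty,+\infty]$. Its integral against the canonical measure of $f$ is zero.
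- **(G4)** [BR, Theorem 10.24] Finite Galois-stable sets of periodic points in $\mathbb P^1(F^{\rm sep})$ whose cardinalities tend to infinity equidistribute to the canonical measure at every $v$.

Choose a finite set $S$ of places such that, for $v\notin S$, the lift $\Phi$ is integral with unit resultant, $\|B_j\|_v=1$ for all $j$, and $\Gamma$ consists of units.

**Lemma 5.1.** *Let $c$ be a cycle of $f$ of length $n$ whose multiplier $\mu$ has a positive power in $\Gamma$. Then*
$$\sum_{x\in c}\ \sum_{v\in S}\ \sum_j\gamma_v(x,\beta_j)=n\sum_j\hat h(\beta_j).$$

*Proof.* Choose lifts $P_i\in\overline F^2$ of the points of $c$, indexed by $\mathbb Z/n\mathbb Z$, with $\Phi(P_i)=P_{i+1}$. This is possible after rescaling $P_0$. Then $H_v(P_i)=0$, and the chain rule gives $\mu=\prod_iW(P_i)$. Hence
$$\log|\mu|_v=\sum_{x\in c}\sum_j\big(H_v(B_j)-r_v-\gamma_v(x,\beta_j)\big).$$
Sum over $v\in S$. Both $\sum_{v\in S}\log|\mu|_v$ and $\sum_{v\in S}r_v$ vanish by the product formula. ∎

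Equidistribution does not apply directly to $\gamma_v(\cdot,\beta_j)$, which is singular at $\beta_j$. The next lemma shows that it suffices to discard very few points.

**Lemma 5.2.** *Let $Z_k\subset\mathbb P^1(F^{\rm sep})$ be Galois-stable finite unions of cycles, with $N_k=|Z_k|\to\infty$. Fix $v\in S$ and $\beta\in\mathbb P^1(F)$. Let $Y_k$ consist of $m_k=\lceil(\log N_k)^2\rceil$ points of $Z_k$ nearest to $\beta$ in the chordal metric at $v$. Then*
$$\limsup_k\frac1{N_k}\sum_{x\in Z_k\setminus Y_k}\gamma_v(x,\beta)\le0 .$$

*Proof.* We drop the index $k$, and first bound $I_v(Z)$ from above. Lift $x\in Z$ to $P_x=(x,1)$, or to $(1,0)$ if $x=\infty$. Write $\Phi(P_x)=a_xP_{f(x)}$. Since $f$ permutes $Z$, at every place $w$ we have
$$(d-1)\sum_xH_w(P_x)=\log\Big|\prod_xa_x\Big|_w .$$
Both $\prod_xa_x$ and $\prod_{x\ne y}P_x\wedge P_y$ lie in $F^\times$. The product formula therefore gives $\sum_wI_w(Z)=0$. By (G1) and (G2),
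$$I_v(Z)\le CN\log N. \tag{5.1}$$

Let $\varepsilon_k=\max_{y\in Y}\|y,\beta\|_v$. By passing to subsequences, it suffices to treat two cases.

*Case 1: $\varepsilon_k\to0$.* For $x\in Z\setminus Y$ and $y\in Y$, the ultrametric inequality gives $\|x,y\|_v\le\|x,\beta\|_v$. By (G1), $\gamma_v(x,y)\ge\gamma_v(x,\beta)-o(1)$, uniformly in $x$ and $y$. Applying (G2) to $Y$ and to $Z\setminus Y$, we get
$$I_v(Z)\ge-2C_vN\log N+2m\sum_{x\in Z\setminus Y}\gamma_v(x,\beta)-o(mN).$$
The claim follows from (5.1), since $\log N=o(m)$.

*Case 2: $\inf_k\varepsilon_k>0$.* Then $\gamma_v(\cdot,\beta)\le A$ on $Z\setminus Y$, with $A$ independent of $k$. By (G3), the function $\min(\gamma_v(\cdot,\beta),A)$ is continuous and has integral at most zero. By (G4), its sum over $Z$ is at most $o(N)$. The points of $Y$ contribute only $O(m)=o(N)$. ∎

### 5.3. Conclusion

**Proof of Theorem A.** Take the cycles of $f$ through the fixed points of $g^{p^k}$ in $U$. By Proposition 3.3 these fixed points are simple, so they are separable over $F$. Let $Z_k$ be the union of these cycles and all their Galois conjugates over $F$.

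Every cycle in $Z_k$ has length at most $\ell p^k$. Since $\Gamma\subset F$, every such cycle satisfies the hypothesis of Lemma 5.1. By Proposition 4.1, $N_k\ge C(p+1)^k$. Hence
$$p^k(\log N_k)^2=o(N_k).$$

For each of the finitely many pairs $(v,\beta_j)$ with $v\in S$, form the set $Y_k$ of Lemma 5.2. Remove from $Z_k$ every cycle that meets one of these sets, and call the remainder $Z_k^*$. Only $O(p^k(\log N_k)^2)=o(N_k)$ points are removed.

Each $\gamma_v$ is bounded below. So Lemmas 5.1 and 5.2 give
$$|Z_k^*|\sum_j\hat h(\beta_j)=\sum_{v\in S}\sum_j\sum_{x\in Z_k^*}\gamma_v(x,\beta_j)\le o(N_k).$$
Since $|Z_k^*|\sim N_k$, every $\hat h(\beta_j)$ vanishes. Thus every critical orbit is finite. ∎

**Proof of Corollary B.** (1) Since $0<|\lambda^\ell-1|<1$, the multiplier $\lambda$ is transcendental over $\mathbb F_p$. So the field generated by the coefficients of $f$ has another absolute value for which $0<|\lambda|<1$.

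We apply [BIJL, Theorem 1.2]: over a complete algebraically closed non-Archimedean field of characteristic $p>d$, a fixed point with $0<|\lambda|<1$ attracts a critical point whose orbit never lands on it. That orbit is infinite. By Theorem A, $f$ is not linearizable.

(2) If $h'=0$, then $f^*dz=\lambda\,dz$, and Theorem D applies.

Suppose that $h'\ne0$. Let $F_1$ be the field generated by the coefficients of $h$. Give $\overline{F_1(\lambda)}$ an absolute value that is trivial on $F_1$ and has $|\lambda|>1$. If $|z|>|\lambda|^{1/(d-1)}$, then $|f(z)|=|z|^d$, so $z$ has an infinite orbit.

Since $1\le\deg h'\le d-1$, there is a critical point $\beta$ with $h'(\beta)=-\lambda$. It satisfies $|\beta|\ge|\lambda|^{1/(d-1)}>1$. Moreover $f(\beta)=h_1(\beta)$, where $h_1=h-zh'\in z^2F_1[z]$.

If $h_1\ne0$, then $|f(\beta)|\ge|\beta|^2$. So $\beta$ has an infinite orbit, and Theorem A applies.

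If $h_1=0$, then $f'=f/z$, so every cycle in $K^\times$ has multiplier $1$. By Propositions 3.3 and 4.1, $f$ is not linearizable. ∎

## 6. Sufficiency of the multiplier condition

We prove (2)⇒(1) in Theorem C. Rescale so that $U=\{|z|<1\}$. Then $g\in\mathcal O[z]$. In this section, "cycle" means a cycle of $g$ in $U$ whose length is a power of $p$, including fixed points.

By condition (2), the zeros of $\delta_k$ in $U$ are simple. Since $|\delta_k|_1=1$,
$$\delta_k=(\text{a unit of }\mathcal O[[z]])\cdot\prod_{x\in U,\ \delta_k(x)=0}(z-x). \tag{6.1}$$

Let $L$ be a complete perfect valued extension of $K$. For $\psi\in1+zL[[z]]$, put $\nabla\psi=(\psi\circ g)/\psi$. For $u\in1+z\mathcal O_L[[z]]$ and a cycle $c$, put $u[c]=\prod_{x\in c}u(x)$. The following lemma is an analogue of Livšic's periodic-orbit criterion for coboundaries.

**Lemma 6.1.** *Let $\psi\in1+zL[[z]]$. Suppose that $u=\nabla\psi$ has integral coefficients and that $u[c]=1$ for every cycle $c$. Then $\psi$ has integral coefficients.*

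*Proof.* The integral series $u_k=\prod_{i<p^k}u\circ g^i$ equals $1$ at every zero of $\delta_k$ in $U$. By (6.1), the series
$$\frac{u_k-1}{\delta_k}=\frac1\psi\cdot\frac{\psi(z+\delta_k)-\psi(z)}{\delta_k}$$
is integral. By Lemma 2.1, $\delta_k\to0$ coefficientwise. So these series converge coefficientwise to $\psi'/\psi$, which is therefore integral.

Write $\psi=\prod_{n\ge1}(1-c_nz^n)$. The coefficient of $z^n$ in $-z\psi'/\psi$ is $\sum_{j\mid n}jc_j^{n/j}$. By induction, $c_n\in\mathcal O_L$ whenever $p\nmid n$.

Since $L$ is perfect, we can write $\psi=\psi_0\psi_1^p$, where $\psi_0=\prod_{p\nmid n}(1-c_nz^n)$ is integral and $\psi_1\in1+zL[[z]]$. The series $\psi_0$ is a unit on $U$, so $(\nabla\psi_0)[c]=1$ by telescoping. The identity $(\nabla\psi_1)^p=u/\nabla\psi_0$ now shows that $\psi_1$ satisfies the same hypotheses as $\psi$.

Repeating the argument $j$ times shows that $\psi$ is congruent to an integral series modulo $z^{p^j}$. As $j$ is arbitrary, $\psi$ is integral. ∎

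We cannot apply the lemma to $\varphi/z$ directly. The series $\nabla(\varphi/z)=qz/g(z)$ is integral, but its product over a nonzero cycle of length $n$ is $q^n$. We cancel these products using the multipliers.

For a nonzero cycle $c$ with multiplier $\mu_c$, put $A_c=\prod_{x\in c}(1-z/x)$. Since $g$ permutes $c$,
$$\nabla A_c=\prod_{x\in c}\frac{g(z)-g(x)}{z-x}\in1+z\mathcal O[[z]].$$
For a cycle $c'\ne c$, telescoping gives $(\nabla A_c)[c']=1$. On $c$ itself,
$$(\nabla A_c)[c]=\prod_{x\in c}g'(x)\prod_{x\ne y\in c}\frac{g(y)-g(x)}{y-x}=\mu_c .$$

If $c$ has length $n$, condition (2) gives $a_c\in\mathbb Z_p$ with $\mu_c^{a_c}=q^n$. Powers with exponents in $\mathbb Z_p$ are defined in $1+zK[[z]]$ as $z$-adic limits. They commute with $\nabla$ and, for integral series, with evaluation on $U$. Put
$$A^{(k)}=\prod_{c\ne\{0\},\ \#c\le p^k}A_c^{a_c},\qquad u^{(k)}=\nabla\Big(\frac{\varphi}{zA^{(k)}}\Big).$$
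The product is finite, and these series have two properties.

- The series $u^{(k)}$ is integral, and $u^{(k)}[c]=1$ for every cycle of length at most $p^k$.
- The coefficient of $z^j$ in $A^{(k)}$ has absolute value at most $|t|^{-2j}$. Indeed, by Lemma 2.1 every point of a nonzero cycle has $|x|\ge|t|^2$. (A sharper lower bound is due to Lindahl and Rivera-Letelier [LR].)

The $A^{(k)}$ need not converge over $K$, so we take their limit in an extension. Fix a nonprincipal ultrafilter on $\mathbb N$. Consider the bounded sequences in $K$, modulo those whose absolute values tend to zero along the ultrafilter. They form a perfect valued field containing $K$. Let $L$ be its completion.

The coefficients of the $A^{(k)}$ define a series $A\in1+zL[[z]]$ whose $j$-th coefficient has absolute value at most $|t|^{-2j}$. Put $\psi=\varphi/(zA)$ and $u=\nabla\psi$.

Each coefficient of $u$ is a polynomial over $K$ in finitely many coefficients of $A$. It is therefore the class of the corresponding coefficients of the $u^{(k)}$, and so $u$ is integral. For $x\in U$, the tails of the series $u^{(k)}(x)$ are small uniformly in $k$. Hence $u(x)$ is the class of the sequence $(u^{(k)}(x))_k$. It follows that $u[c]=1$ for every cycle $c$.

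By Lemma 6.1, $\psi$ is integral. Thus $\varphi=zA\psi$ converges for $|z|<|t|^2$. This completes the proof of Theorem C. ∎

**A remaining question.** The criterion in Theorem C involves infinitely many cycles. I do not know whether it is equivalent to the algebraic condition in Theorem D.
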